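# Superexponential torsion and the hardness of modular character formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lusztig's character formula for $SL_N$ fails at every prime between $2N$ and $N^{cN}$. Under a weak form of Cramér's conjecture it also fails at primes that are doubly exponential in $N$. We further prove that expanding products in the $p$-canonical basis is PSPACE-hard for every fixed $p$. Consequently, unless PSPACE = PP, there is no combinatorial formula, even with signs, for $p$-Kazhdan–Lusztig polynomials, for simple or tilting characters of $GL_N$, or for decomposition numbers of symmetric groups.

## Introduction

Let $b_w$ and ${}^pb_w=\sum_y {}^ph_{y,w}\,\delta_y$ be the Kazhdan–Lusztig and $p$-canonical bases of the Hecke algebra of $S_N$. The polynomials ${}^ph_{y,w}\in\mathbb Z[v^{\pm1}]$ record the stalks of indecomposable parity sheaves in characteristic $p$ [JMW].

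Call $p$ a *torsion prime* for $S_N$ if ${}^pb_w\ne b_w$ for some $w$. Equivalently, the integral intersection cohomology complex of some Schubert variety has $p$-torsion in a stalk or costalk. If $p\ge 2N$ is a torsion prime, then Lusztig's character formula for $SL_N$ fails in characteristic $p$ ([So], [W1, §7]).

Fiebig and Williamson [FW] showed that the Braden–MacPherson algorithm computes the stalks of parity sheaves. Two questions lie behind their work. For which $p$ is the answer the same as in characteristic zero? When it is not, can the linear algebra in the algorithm be replaced by a combinatorial formula?

**Previous results.** Lusztig's formula holds for large $p$ [AJS]. Fiebig [Fi] gave an explicit bound, which is doubly exponential in a power of $N$. Williamson [W1], with an appendix joint with Kontorovich and McNamara, proved that the largest torsion prime grows at least exponentially. To my knowledge this is the best previous lower bound.

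For a prescribed prime $p$, Polo's example gives torsion in $S_{4p}$. Baine and Tubbenhauer [BT] deduce that ${}^pb_w\neq b_w$ for almost all $w$ as $N\to\infty$. The known algorithms for ${}^pb_w$ are not combinatorial (see the discussion in [GW]), but I know of no earlier obstruction to a signed combinatorial formula.

**New results.** The letters $c,c'$ denote positive constants, which we do not optimise.

**Theorem A.** *For all large $N$, every prime $p\le N^{cN}$ is a torsion prime for $S_N$. Hence Lusztig's formula for $SL_N$ fails for every prime $p$ with $2N\le p\le N^{cN}$.*

Thus each prime $p$ already occurs in rank $O(\log p/\log\log p)$.

Put $L_0=3$ and $L_{n+1}=L_n^2-2$, so that $2^{2^n}\le L_n\le 3^{2^n}$.

**Theorem B.** *For all large $N$ and all $n\le cN\log N$, every prime factor of each of the following integers is a torsion prime for $S_N$:*

1. *the Fermat number $2^{2^n}+1$;*
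2. *the integers $JL_n-j$ with $1\le J\le N^{cN}$ and $|j|<2J$.*

*Suppose that, for some $C$, the interval $[x,x+(\log x)^C]$ contains a prime for all large $x$. Then, for all large $N$, Lusztig's formula for $SL_N$ fails at some prime $p>\exp(N^{c'N})$.*

Only the last assertion is conditional. It shows that the doubly exponential shape of Fiebig's bound is necessary if Cramér's conjecture holds.

For a set $I$ of simple reflections, let $w_I$ be the longest element of $W_I$, and put $b_I=b_{w_I}$. Let $m_p(I_1,\dots,I_r;w)$ be the coefficient of ${}^pb_w$ in $b_{I_1}\cdots b_{I_r}$, evaluated at $v=1$. Define $m_0$ in the same way using $b_w$.

**Theorem C.** *For each fixed prime $p$, computing $m_p$ is PSPACE-hard. Two evaluations suffice to decide an instance of a PSPACE-complete problem.*

A function is in GapP if it is a difference of two #P functions. That is, it is a signed count of polynomial-size objects recognisable in polynomial time. This is a generous meaning of "combinatorial formula". The coefficients of ordinary Kazhdan–Lusztig polynomials of $S_N$ are in GapP, by Brenti's lattice path formula [Br].

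**Theorem D.** *Let $F$ be any one of the following functions.*

1. *The values ${}^ph_{y,w}(1)$ for symmetric groups, for any one fixed prime $p$.*
2. *The decomposition numbers $[\Delta(\lambda):L(\mu)]$ of $GL_N$.*
3. *The weight multiplicities $\dim L(\lambda)_\mu$ of simple $GL_N$-modules.*
4. *The tilting multiplicities $(T(\lambda):\nabla(\mu))$ of $GL_N$.*
5. *The decomposition numbers $[S^\lambda:D^\mu]$ of symmetric groups.*

*In (2)–(5) the characteristic is part of the input, and all inputs are in unary. Then $\mathrm{PSPACE}\subseteq \mathrm{PP}^F$. Moreover, if $F\in\mathrm{GapP}$, then $\mathrm{PSPACE}=\mathrm{PP}$.*

**Method.** All four theorems come from Proposition 2, which realises multiplication by a graph polynomial as a local intersection form. Computing such a form as an Euler class on a smooth fibre is Williamson's method [W2], and the examples of Kashiwara–Saito and Polo are the models for ours. The factor $\log N$ comes from adapting the recursive construction of $N$ curves with $N\log N$ tangencies ([PS]; see [AK]).

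## 1. Networks

Put $h_j(y,z)=\sum_{i=0}^j y^iz^{j-i}$. A *network* $\mathcal N$ has finitely many vertices $u$. Each has a *weight* $d_u\ge1$, a *side* L or R, and a variable $y_u$. There are two kinds of *factors*, and both may be repeated:

- an *edge* joins vertices $u,u'$ on opposite sides and contributes $y_u+y_{u'}$;
- an *arrow* $u\to u'$ joins distinct vertices on the same side and contributes $h_{d_{u'}-1}(y_u,y_{u'})$.

The network is *acyclic* if its arrows form no directed cycle. Its *size* is $\sum_u d_u(1+\deg u)$. We often identify a vertex with its variable.

Let $e$ be the product of all the factors. For a commutative ring $O$, put
$$A_O=O[y_u]/(y_u^{d_u}),\qquad M_O(\mathcal N)=eA_O .$$
Adding vertices, and factors with product $e'$, replaces $M$ by $e'\cdot M[y_{\rm new}]/(y_{\rm new}^{d_{\rm new}})$. This operation respects direct sum decompositions of $M$ over the old variables occurring in $e'$.

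**Lemma 1.** *Let $M$ be a module over the old variables, and let $y$ be a new variable.*

*(a) Suppose $y^d=gH$ on $M[y]$, with $g,H$ monic in $y$. Then $H\cdot M[y]/(y^d)\cong M[y]/(g)$.*

*(b) Suppose $z_i^{d_i}=0$ on $M$, and $d=\sum d_i$. Then (a) applies with $H=\prod h_{d_i-1}(y,z_i)$ and $g=\prod(y-z_i)$.*

*(c) Suppose $6$ is invertible, $r\le3$, and $a_1^2=\dots=a_r^2=0$. Then $\prod_i(y+a_i)\cdot M[y]/(y^r)$ has $(a_1+\dots+a_r)M$ as a direct summand over the old variables.*

*Proof.* Multiplication by a monic polynomial is injective on $M[y]$, which gives (a). Part (b) follows from $(y-z)h_{d-1}(y,z)=y^d-z^d$.

For (c), put $\ell=\sum a_i$. Modulo $y^r$ the product equals $\sum_{j=1}^r y^{r-j}\ell^j/j!$. In its multiplication matrix in the basis $1,y,\dots,y^{r-1}$, every entry is divisible by $\ell$, and one entry equals $\ell$. Row and column operations split off that entry. ∎

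When (b) has a single factor, the result is $M$ itself, with $y$ acting as $z_1$. We call this *copying*.

A *splitting* of a network replaces each vertex by a tree of vertices of the same weight and side, joined by arrows. The incident factors are distributed among these vertices. By copying, a splitting does not change $M_O$.

## 2. Networks as intersection forms

A *program* starts from a row of *cables* $c$ of thicknesses $d_c\ge1$. They occupy consecutive blocks of $N=\sum d_c$ positions. There are three moves.

- A *reset* of $c$ creates a vertex of weight $d_c$ and of either side. The cable carries this vertex until its next reset.
- A *swap* exchanges two adjacent cables.
- A *contact* involves adjacent cables $c$ (left) and $c'$ (right), carrying vertices $u$ and $u'$. It leaves them in place and creates a factor as follows.

| sides of $u,u'$ | factor | shape $(i,j)$ |
|---|---|---|
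| L, R | edge | $(1,1)$ |
| L, L | arrow $u\to u'$ | $(1,d_{c'}-1)$ |
| R, R | arrow $u'\to u$ | $(d_c-1,1)$ |

Swaps and contacts are called *meetings*. We impose one rule: **any two cables meet at most once.** The program *draws* the network formed by its vertices and factors.

We turn the moves into a sequence $I_1,\dots,I_r$ of sets of simple reflections of $S_N$:

- A reset gives the set of simple reflections inside the cable's current block.
- A swap gives the singletons in a reduced word for the block transposition.
- A contact of shape $(i,j)$ gives the set of simple reflections inside the window formed by the last $i$ positions of $c$ and the first $j$ positions of $c'$.

Let $I$ be the set of simple reflections inside the final blocks. Let $x$ be the product of the block transpositions. Put
$$\chi=\prod_{\rm resets}(d_c-1)!\prod_{\rm contacts}i!\,j! .$$

**Proposition 2.** *Suppose the program draws $\mathcal N$. Let $k=\mathbb F_p$, or $k=\mathbb Q$ if $p=0$. Then*
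$$m_p(I_1,\dots,I_r,I;\,xw_I)=\chi\cdot\dim_k M_k(\mathcal N).$$

*Proof.* Let $G=GL_N(\mathbb C)$. Let $Y$ be the smooth projective variety of sequences of complete flags $(E^0,\dots,E^r)$ in which $E^0$ is standard, and $E^{a-1},E^a$ have the same image in $G/P_{I_a}$ for each $a$. Let $f:Y\to G/P_I$ send a sequence to the image of $E^r$.

The map $f$ is $B$-equivariant, so it is transverse to the opposite cell $S$ through $x$. We use the following result [JMW, §§3, 4.1]: the multiplicity in question is the total rank over $k$ of the intersection form on $H_*(f^{-1}(x))$, taken in $f^{-1}(S)$.

If the fibre is smooth, with normal bundle $\nu$ in $f^{-1}(S)$, then Poincaré duality identifies this form with $(\alpha,\beta)\mapsto\int\alpha\beta\,c_{\rm top}(\nu)$. Its rank is then the rank of multiplication by $c_{\rm top}(\nu)$.

*Step 1: a subvariety of the fibre.* Write $\mathbb C^N=\bigoplus V_c$ according to the initial blocks. An ordering of the cables, together with a complete flag in each $V_c$, determines a flag in $\mathbb C^N$. Call such a flag *split*.

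Define $F\subset Y$ by following the moves, keeping the flag split for the current order after each move.

- At a reset, choose any new flag in $V_c$.
- At a swap, keep the flags in all the $V_c$ and change the order. There is a unique gallery of the given reduced type between these two split flags.
- At a contact, the window consists of a quotient $U$ of $V_c$ of dimension $i$ and a subspace $U'\subset V_{c'}$ of dimension $j$. Choose any new flags in $U$ and $U'$.

Then $F$ is a tower of flag bundles, and $F\subset f^{-1}(x)$.

*Step 2: $F$ is open in the fibre.* The torus acting by a scalar $t_c$ on each $V_c$ fixes $F$ pointwise. Filter $TY|_F$ by the relative tangent bundles of the moves. Its invariant part is $TF$.

A contact of $c,c'$ contributes $\operatorname{Hom}(U,U')$, of weight $t_{c'}/t_c$. A swap contributes a bundle of weight $t_c/t_{c'}$. By our rule, each nontrivial weight space comes from a single meeting.

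Let $\xi\in\ker df$ lie in the weight space of the meeting of $c,c'$. Write $\xi_a\in T_{E^a}(G/B)$ for its components. Suppose step $a$ is not part of this meeting. Then the fibre of $G/B\to G/P_{I_a}$ has no tangent vector of this weight at $E^{a-1}$ or at $E^a$. So $\xi_{a-1}=0$ if and only if $\xi_a=0$. For the same reason, $df(\xi)=0$ gives $\xi_r=0$.

Since also $\xi_0=0$, the components vanish before and after the meeting. For a contact this gives $\xi=0$. It does so for a swap too, because the Bott–Samelson map of a reduced word is an isomorphism over the open cell.

Thus $\ker df=TF$ along $F$. Hence $F$ is open and closed in $f^{-1}(x)$.

*Step 3: the fibre is connected.* Let $Y_a$ be the variety formed by the first $a$ steps. Its image in $G/B$ is closed and $B$-stable. So it meets any fibre of $G/B\to G/P$ in a union of Schubert varieties, which is connected or empty.

Therefore, if the proper map $Y_a\to G/B$ has connected fibres, so does $Y_a\to G/P$. The fibres of $Y_{a+1}\to G/B$ are fibres of $Y_a\to G/P_{I_{a+1}}$. By induction $f$ has connected fibres, and so $f^{-1}(x)=F$.

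*Step 4: the Euler class.* The weights of $T_xS$ are the $t_{c'}/t_c$ for which $c$ is to the left of $c'$ both initially and finally. These include all contact weights and no swap weights. By Step 2,
$$\nu=\bigoplus_{\rm contacts}\operatorname{Hom}(U,U').$$

To an L-vertex on $c$, attach the hyperplane $H$ in the flag of $V_c$, and put $y=c_1(V_c/H)$. To an R-vertex, attach the line $\ell$, and put $y=c_1(\ell^*)$. Each of these subspaces is unchanged during the life of its vertex.

The resulting map $F\to\prod_u\mathbb P^{d_u-1}$ is a tower of flag bundles. It makes $H^*(F;k)$ a free $A_k$-module of rank $\chi$.

The three types of contact give the bundles $\operatorname{Hom}(V_c/H,\ell')$, $\operatorname{Hom}(V_c/H,H')$ and $\operatorname{Hom}(V_c/\ell,\ell')$. Since $c(H^*)=(1-y)^{-1}$ and $c(V_c/\ell)=(1-y)^{-1}$, their top Chern classes are, up to sign, the factors in the table. So $c_{\rm top}(\nu)=\pm e$. ∎

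In particular, **if $A_{\mathbb Z_p}/eA_{\mathbb Z_p}$ has torsion, then $p$ is a torsion prime for $S_N$.**

## 3. Drawing networks

**Lemma 3.** *An acyclic network of size $s$ has a splitting that is drawn by a program with $N=s$. The program can be computed in time polynomial in $s$.*

*Proof.* Put the L-vertices first, ordered so that their arrows point right. Put the R-vertices next, ordered so that their arrows point left.

Replace each vertex $u$ by a group of $1+\deg u$ consecutive cables of thickness $d_u$. Reset them all, and make a contact between each two neighbours in a group.

List the factors in any order. Assign the first $\deg u$ cables of the group of $u$ to the factors at $u$, in the order of the list. Call the last cable of the group its *spare*.

Sort the row so that the two cables of the first factor come first, then the two of the second, and so on, with the spares at the end. Swap only pairs that are out of order. Finally, make the contacts for the factors.

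Cables in one group keep their relative order, and so do the two cables of a factor. Hence no pair meets twice. ∎

We also need a *relative form* of this construction. Suppose an old row of cables stands to the left of the new cables and has met none of them. Suppose some old cables carry L-vertices of weight 2, which are to be identified with such vertices of the new network.

Treat each identification as one more arrow. List these arrows first, in the order of the old row, and keep all old cables in their relative order. Then no two old cables meet. We may also place any chosen set of spares consecutively at the right end.

A *chain* of width $\kappa$ and length $L$ is a network without arrows that is a union of $L$ subnetworks of size at most $\kappa$, called *stages*. Each edge lies in exactly one stage. A vertex lying in more than one stage lies in exactly two consecutive stages, and is an L-vertex of weight 2.

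**Lemma 4.** *Fix $\kappa\ge2$. There is $c>0$ such that, for all large $N$, every chain of width $\kappa$ and length at most $cN\log N$ has a splitting drawn by a program of total thickness $N$.*

*Proof.* We cut the chain into runs of consecutive stages and draw the runs in parallel, reusing cables.

*Workers and tasks.* Each run has a *worker*. This is a set of at most $2\kappa$ consecutive cables, carrying the vertices that the drawn part of the run shares with the rest of the chain. An empty worker is recorded as a marked gap in the row. Cables belonging to no worker are *idle*.

A *task* draws the next stage of a run by the relative form of Lemma 3, with the worker as the old row. Vertices that only need to be passed along are added to the stage as isolated vertices. The appropriate spares form the new worker, and the other cables become idle.

A task needs at most $k_0=k_0(\kappa)$ new cables, called *helpers*, each of thickness at most $\kappa$. Helpers may have been used before. They must stand immediately to the right of the worker, and must have met neither the worker nor each other.

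*Blocks.* Put $k=1+k_0\kappa$. A block of level 0 consists of one empty worker and $2\kappa+1$ cables of each thickness $1,\dots,\kappa$.

A block of level $l+1$ begins as $k$ blocks of level $l$ side by side, which run their programs separately. Each has $m=k^l$ workers and at least $m$ idle cables of each thickness. We now let every worker of the first block perform one task.

Label the other blocks, from left to right, by the pairs $(i,d)$ with $1\le i\le k_0$ and $1\le d\le\kappa$, in lexicographic order. Mark $m$ idle cables of thickness $d$ in block $(i,d)$. In the first block, mark the $m$ workers. In each block, number the marked items from left to right.

If worker $j$ needs an $i$-th helper of thickness $d$, give it marked cable $j$ of block $(i,d)$.

Interleave the blocks in the following order. For $j=1,\dots,m$, first list, block by block, all unlisted cables that precede marked item $j$ in their own block. Then list worker $j$ and its helpers. At the end, list the remaining cables block by block.

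This preserves the order inside each block and keeps every worker consecutive. It also preserves the relative order of the cables of each task, so these have still not met across blocks. Now perform the tasks.

Every meeting at this level is between cables from different blocks of level $l$, and no pair meets twice at this level. So the rule holds by induction.

*Counting.* A block of level $n$ has thickness $O(k^n)$ and allows $nk^{n-1}$ tasks. The number of tasks available to each worker is known in advance. So any chain of length at most $nk^{n-1}$ can be cut into suitable runs, with unused tasks skipped.

Finally, identify the vertices shared by different runs. This takes one more application of the relative form of Lemma 3, with $O(k^n)$ new cables. The total thickness is $O(k^n)$. Take $n$ as large as possible and pad with unused cables. ∎

## 4. Large torsion primes

In this section $p\ge5$ and $O=\mathbb Z_p$. We build chains stage by stage, passing along a bounded number of L-vertices of weight 2, called *terminals*. A chain *contains* a module $M'$ if $M'$ is a direct summand of $M_O$ over the terminal variables.

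By Lemma 1(c), we may impose as a factor any sum of at most three L-variables of weight 2, repetitions allowed. This costs one R-vertex and at most three edges.

Suppose that the product of any two terminals vanishes on $M'$. Adjoin a new terminal $a$, and impose the factor $a+a_1+a_2$ or $a+a_1$. By copying, we still contain $M'$, now with $a$ acting as $a_1+a_2$ or as $a_1$. Thus we can add terminals and pass them along at bounded cost.

Let $C(\alpha,\beta)$ denote $O[\varepsilon]/(\varepsilon^2)$ with terminals $a=\alpha\varepsilon$ and $b=\beta\varepsilon$. Multiplying $(\alpha,\beta)$ by a unit does not change this module. Starting from one vertex and using binary expansions, we obtain:

> **(∗)** For positive integers $\alpha,\beta$, some chain of bounded width and length $O(\log(\alpha+\beta))$ contains $C(\alpha,\beta)$.

Suppose a terminal $z$ acts on such a summand as $\gamma\varepsilon$, with $0\ne\gamma\in p\mathbb Z_p$. Join $z$ to a new R-vertex of weight 1, so that $e$ becomes $ez$. Then
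$$O/\gamma O\ \subset\ eA_O/ezA_O\ \subset\ A_O/ezA_O.\tag{1}$$
So the enlarged chain exhibits $p$ as a torsion prime.

**Proof of Theorem A.** For $p\ge5$, apply (∗) with $(\alpha,\beta)=(1,p)$, and then (1). The chain has length $O(\log p)$, so Lemma 4 and Proposition 2 apply.

For $p=2,3$, join vertices $y,z$ of weights $2$ and $p$ by $p$ edges. Then $e=p\,yz^{p-1}$, which gives $p$-torsion. ∎

For Theorem B we need a stage that extracts square roots.

**Lemma 5.** *There is a fixed stage with the following property. Suppose a chain contains $C(2+x,2-x)$, and $2+x=x'^2$ with $x'\in O^\times$. Then the chain extended by this stage contains $C(2+x',2-x')$.*

*Proof.* Take nine new square-zero variables $u,v,u',v',P,q_1,q_2,r_1,r_2$. Put $Q=q_1+q_2$ and $R=r_1+r_2$, and let
$$\begin{aligned}G(u,v)&=(u+v+P)(u+Q)(v+R)\\&=uv(P+Q+R)+uR(P+Q)+vQ(P+R)+PQR.\end{aligned}$$
Impose the six linear factors of $e'=G(u,v)G(u',v')$.

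Let $A'$ be the algebra generated by the nine variables. Let $T$ be the part of $e'A'$ on which the involution $(u,v)\leftrightarrow(u',v')$ acts by $-1$. It is a direct summand over $P,q_1,r_1$.

Since $e'$ has degree 6, and degrees 0 and 9 of $A'$ are invariant, $T$ lies in degrees 7 and 8. The part $T_7$ is spanned by $e'\xi$ and $e'\eta$, where $\xi=u-u'$ and $\eta=v-v'$. The anti-invariant part of $A'_8$ is dual to $O\xi\oplus O\eta$.

The coefficients of $uvu'v'$ in $e'\xi^2$, $e'\xi\eta$ and $e'\eta^2$ are respectively
$$-2Q^2(P+R)^2,\qquad -2Q^2R^2,\qquad -2R^2(P+Q)^2 .$$
Now multiply by $P$, $r_1$ or $q_1$ and take the top coefficient. After removing the common unit $-8$, the maps from degree 7 to degree 8 have matrices
$$P=\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad r_1=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad q_1=\begin{pmatrix}0&0\\0&1\end{pmatrix}.$$
In particular $T_7$ and $T_8$ are free of rank 2.

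On the given summand we may assume $a=\varepsilon$ and $b=\lambda\varepsilon$, where $\lambda=(2-x)/(2+x)$. Impose the factor $a+P$. By copying, we obtain $T$ with $b$ acting as $\lambda P$.

Form new terminals $a'=4r_1+b$ and $b'=4q_1+b$. Their sum $\Sigma=4I+2\lambda P$ has determinant $16(1+\lambda)=64/(2+x)$, which is a unit. The endomorphism $2\Sigma^{-1}(a'-b')$ of $T_7$ has trace 0 and determinant $-(2+x)$.

Its eigenvalues $\pm x'$ are distinct modulo $p$, so it is diagonalisable over $O$. For an eigenvector $\omega$ with eigenvalue $x'$,
$$a'\omega=\tfrac14(2+x')\Sigma\omega,\qquad b'\omega=\tfrac14(2-x')\Sigma\omega .$$
This eigenspace and its image under $\Sigma$ form the required summand. ∎

**Proof of Theorem B.** Let $\phi(x)=x^2-2$. Then
$$\phi^n(3)=L_n,\qquad \phi^n(5/2)=(2^{2^{n+1}}+1)/2^{2^n}.$$
In case (1) take $J=1$ and $j=0$, and shift $n$ by one. After shrinking $c$, Theorem A covers the primes $p\le4J$.

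So suppose that $p>4J$ and $\phi^n(K)\equiv\theta \pmod p$, where $K\in\{3,5/2\}$ and $\theta=j/J$. Then $\theta\not\equiv\pm2$, because $0<2J\pm j<4J$.

Put $K_i=\phi^{n-i}(K)$. No $K_i$ with $i\ge1$ vanishes modulo $p$, since otherwise $K_0\equiv\pm2$. Hensel's lemma therefore gives $x_0=\theta$ and units $x_1,\dots,x_n\in\mathbb Z_p$ with
$$x_{i+1}^2=2+x_i,\qquad x_i\equiv K_i\pmod p.$$
We have $x_n\ne K$, because the rational number $\phi^n(K)$ exceeds 2, while $\theta<2$.

Use (∗) to obtain $C(2J+j,2J-j)\cong C(2+\theta,2-\theta)$. Applying Lemma 5 $n$ times gives $C(2+x_n,2-x_n)$. On this module
$$a+5b=4(3-x_n)\varepsilon,\qquad a+9b=8(\tfrac52-x_n)\varepsilon .$$
Apply (1) to the sum that corresponds to $K$. The chain has bounded width and length $O(n+\log 2J)$. Lemma 4 and Proposition 2 now prove the unconditional assertions.

For the last assertion, take $J=\lfloor N^{cN}\rfloor$ and $n=\lfloor c_1N\log N\rfloor$. If $c_1>0$ is small enough, then $(\log JL_n)^C<2J$ for large $N$. So one of the integers in (2) is a prime, and it is at least $2^{2^n}$. ∎

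## 5. Hardness

Let $k=\mathbb F_p$. For $X\subset\{0,1\}^m$, let $F_j(X)$ be the space of functions $X\to k$ given by polynomials of degree at most $j$. Put
$$\Phi(X)=2\sum_{j=0}^m\dim F_j(X).$$

**Proposition 6.** *Let $X$ be given by a Boolean circuit. In time polynomial in $\log p$ and the size of the circuit, one can compute integers $n_i$ and acyclic networks $\mathcal N_i$ of polynomial size such that*
$$\Phi(X)=\sum_i n_i\dim M_k(\mathcal N_i).$$
*For fixed $p$, a single network with coefficient 1 suffices.*

The proof occupies §5.1 and §5.2.

### 5.1. Colours

Let $\Lambda$ be a $k[t]$-module. A *colour of type $\Lambda$* is an acyclic network with $M_k\cong\Lambda$, in which some L-vertex acts as $t$ and some R-vertex acts as $-t$. Two vertices of weight 1 give the *zero colour*.

We want colours of type $K_d=k[t]/(t^d)$, at least up to integer linear combinations of modules.

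*Small or fixed $p$.* Let $q\ge d$ be the least power of $p$. Join vertices $y,y'$ of weight $q$ by $q-1$ edges. Since $y'^q=(y'+y)^q$ modulo $y^q$, Lemma 1(a) gives $K_q$ with $y'=-y$. Joining $y$ to an R-vertex of weight 1 by $q-d$ edges gives $K_d$. The size is polynomial in $p$ and $d$.

*The case $p\ge\max(d,5)$.* The construction (∗) also works over $k$. Apply it to $(1,p-1)$.

Each addition raises the degree of $e$ and the top degree of $A_k$ by the same amount. These degrees therefore always differ by one, so $\dim M_k\le2$. Hence $M_k$ is exactly $k[\varepsilon]/(\varepsilon^2)$.

Copy the second terminal to an R-vertex of weight 2 using one edge. We obtain a network $\mathcal E$ without arrows, of size $O(\log p)$. It has an L-vertex acting as $\varepsilon$ and an R-vertex acting as $-\varepsilon$.

We now construct a colour of type $K_2^{\otimes D}$, with $t=\varepsilon_1+\dots+\varepsilon_D$, by induction on $D$. Its distinguished vertices $z=t$ and $z'=-t$ will have weight $D+1$. For $D=0$ take the zero colour.

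Adjoin a copy of $\mathcal E$, modified as follows. Each L-vertex of weight $i$ is given weight $i(D+1)$ and $i$ arrows to $z$. Each R-vertex is treated likewise, with arrows to $z'$.

By Lemma 1(b), the relations of the new variables become $(y-z)^i=0$ and $(y-z')^i=0$ respectively. Since $z+z'=0$, the edge factors are unchanged by these translations. So the module is tensored with $k[\varepsilon]/(\varepsilon^2)$, and there are vertices acting as $t+\varepsilon$ and $-t-\varepsilon$.

Copy these two vertices by arrows to new vertices of weight $D+2$. This is valid because $(t+\varepsilon)^{D+2}=0$. No vertex is both a source and a target of arrows, so the network is acyclic. Its size is polynomial in $D$ and $\log p$.

Finally, the Clebsch–Gordan rule $K_2\otimes K_i\cong K_{i-1}\oplus K_{i+1}$ holds for $1\le i<p$. In the split Grothendieck group it gives
$$[K_d]=\sum_i(-1)^i\binom{d-1-i}{i}\,[K_2^{\otimes(d-1-2i)}].\tag{2}$$

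### 5.2. List colourings

Take the zero colour and three further colours $s,s',t$. Let $\Lambda$ be the tensor product of their modules.

Consider a bipartite graph in which each vertex $u$ has a list $\mathcal L_u\subset\{0,s,s',t\}$. Adjoin its vertices by Lemma 1(b), with arrows to the listed colour vertices on the same side. Then adjoin its edges. The resulting network is acyclic.

Put $z_u=y_u$ on side L and $z_u=-y_u$ on side R. The module of the network is $e_0\mathcal A$, where
$$\mathcal A=\Lambda[z_u]\Big/\Big(\prod_{c\in\mathcal L_u}(z_u-c)\Big),\qquad e_0=\prod_{\text{edges }uu'}(z_u-z_{u'}).$$
Its dimension is additive in each of the three colour modules. By §5.1, it therefore suffices to arrange that $\dim e_0\mathcal A=\Phi(X)$ when
$$\Lambda=k[s,s',t]/(s^\alpha,s'^\beta,t^\gamma),$$
with $\alpha,\beta,\gamma$ and the graph of polynomial size.

For a colouring $\sigma$ from the lists, put
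$$D(\sigma)=\prod_u\ \prod_{c\in\mathcal L_u\setminus\{\sigma(u)\}}(\sigma(u)-c).$$
For a polynomial $g$, Lagrange interpolation shows that $\sum_\sigma g(\sigma)/D(\sigma)$ is the coefficient of $\prod z_u^{|\mathcal L_u|-1}$ in the remainder of $g$ modulo the list relations. Let $\tau(g)$ be the coefficient of $s^{\alpha-1}s'^{\beta-1}t^{\gamma-1}$ in this sum.

The pairing $\tau(gg')$ on $\mathcal A$ is nondegenerate, since the relations are monic. Hence $\dim e_0\mathcal A$ is the rank of the form $\tau(e_0gg')$. Only proper colourings contribute to this form, each with *multiplier* $e_0(\sigma)/D(\sigma)$.

We now build the graph. Fix a palette $(c_0,c_1,c_2)$ indexed by $\mathbb Z/3$, and let $\Delta=\prod_i(c_i-c_{i+1})$.

*Bits.* Take six vertices $(i,\mathrm L),(i,\mathrm R)$ with lists $\{c_i,c_{i+1}\}$. Join $(i,\mathrm L)$ to $(i+1,\mathrm R)$, and $(i,\mathrm R)$ to $(i+1,\mathrm L)$. If a vertex of this hexagon takes its second colour, so must the next one. So there are exactly two proper colourings, in which the vertices of index $i$ have colour $c_{i+b}$, for $b=0$ or $1$. Both have multiplier $\pm1$.

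*The constant 0.* For each $i$, join $(i,\mathrm L)$ to a new R-vertex with list $\{c_{i+1}\}$. This forces $b=0$ and contributes $\pm\Delta$.

*The constraint NAE$(b_0,b_1,b_2)$, "not all equal".* For each $i$, add an R-vertex with the full palette as its list. Join it to the vertex $(i+j,\mathrm L)$ of the bit $b_j$, for $j=0,1,2$.

Its neighbours have colours $c_{i+j+b_j}$. They use all three colours if the bits are equal, and exactly two otherwise. So the colouring extends exactly when the constraint holds, and then uniquely.

The nine edges form three orbits under rotation of the palette, and contribute $\pm\Delta^3$. The denominators contribute $\pm\Delta^2$. So the multiplier is $\pm\Delta$.

These gadgets express negation, as NAE$(a,a,b)$, and the clause $a\vee b$, as NAE$(a,b,0)$. The relation $z=a\wedge b$ is the conjunction of $\neg z\vee a$, $\neg z\vee b$ and NAE$(a,b,\neg z)$.

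Encode the circuit in this way with the palette $(0,s,s')$, and force its output to be 1. The proper colourings then correspond bijectively to $X$. All have multiplier $\pm(ss'(s-s'))^r$, where $r$ is the number of constants and constraints.

For each of the $m$ input bits, add one more bit with palette $(0,s,t)$. Join its vertex $(0,\mathrm R)$ to the vertex $(0,\mathrm L)$ of the input bit. Both have list $\{0,s\}$. So the new bit is the negation of the input, and the multiplier gains a factor $\pm s$.

Choose
$$\alpha=m+2r+1,\qquad \beta=r+1,\qquad \gamma=2m+2 .$$
Then every multiplier equals $\pm s^{\alpha-1}s'^{\beta-1}$ in $\Lambda$. Therefore
$$\tau(e_0gg')=\sum_{x\in X}\pm\,[t^{2m+1}]\ \big(g(\sigma_x)g'(\sigma_x)\big)\big|_{s=s'=0},$$
where $\sigma_x$ is the colouring attached to $x$, and the sign depends only on $x$.

At $s=s'=0$, each $z_u$ becomes $0$, $tx_i$ or $t(1-x_i)$, and every $tx_i$ occurs. So the homogeneous polynomials of degree $j$ give exactly $t^jF_j(X)$.

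The form pairs degree $j$ with degree $2m+1-j$. For $j\le m$ the space $F_{2m+1-j}(X)$ contains all functions on $X$, so this pairing has rank $\dim F_j(X)$. By symmetry the total rank is $\Phi(X)$. This proves Proposition 6. ∎

### 5.3. Proof of Theorem C

The following problem is PSPACE-complete [GKMP]. We are given a 3-CNF formula in $n$ variables and two distinct satisfying assignments $u_0,u_1$. We must decide whether they are connected in the subgraph $\Gamma$ of the $n$-cube induced on the satisfying assignments.

Write an edge of the cube as a word in $\{0,1,*\}^n$ with one $*$. Let $X$ consist of all words in $\{0,1,*\}^n$ other than $u_0$ and the edges of $\Gamma$. Let $X'=X\setminus\{u_1\}$.

Encode the letters $0,1,*$ as $10,01,00$. Then $X,X'\subset\{0,1\}^{2n}$ are given by circuits of polynomial size. The space $F_j(X)$ is spanned by the functions that depend on at most $j$ letters. We claim that
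$$u_0,u_1\text{ are not connected in }\Gamma\iff \Phi(X)-\Phi(X')=2(n+1).\tag{3}$$

Let $\delta$ be the indicator function of $u_1$. The difference $\dim F_j(X)-\dim F_j(X')$ is 1 if $\delta\in F_j(X)$, and 0 otherwise. It is 1 for $n\le j\le 2n$. So the right side of (3) says that $\delta\notin F_{n-1}(X)$. Equivalently, some $\psi:X\to k$ orthogonal to $F_{n-1}(X)$ has $\psi(u_1)\neq0$.

Extend $\psi$ by zero to $\{0,1,*\}^n$. Orthogonality says that, in each coordinate,
$$\psi(\dots0\dots)+\psi(\dots1\dots)+\psi(\dots*\dots)=0 .$$
Every function on $\{0,1\}^n$ has a unique extension satisfying these equations. The extension vanishes outside $X$ exactly when $\psi(u_0)=0$ and $\psi(u)=-\psi(u')$ for all edges $uu'$ of $\Gamma$.

If $u_1$ is connected to $u_0$, these conditions force $\psi(u_1)=0$. Otherwise take $\psi(u)=(-1)^{|u|}$ on the component of $u_1$, and zero on the rest of the cube, where $|u|$ is the number of ones in $u$. This proves (3).

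For fixed $p$, Proposition 6, Lemma 3 and Proposition 2 compute each of $\Phi(X)$ and $\Phi(X')$ from one value of $m_p$. ∎

## 6. Proof of Theorem D

We use standard facts from [FFK], which also hold relative to an oracle. The class GapP is closed under uniform sums of exponentially many terms and uniform products of polynomially many terms. The zero set of a GapP function lies in PP, and PP ⊆ PSPACE.

Say that a function is *expressible in $F$* if it is built by such sums and products from $F$ and functions computable in polynomial time. It then lies in $\mathrm{GapP}^F$, and it lies in GapP if $F$ does.

By Proposition 6, Lemma 3 and Proposition 2, the right side of (3) is an explicit integer linear equation in polynomially many values of $m_p$. Here we clear the denominators $\chi$, which have polynomially many digits. Since PSPACE is closed under complement, it suffices to express those values of $m_p$ in $F$.

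**(1)** Let $H$ be the matrix $({}^ph_{y,w}(1))$. At $v=1$, the coefficient $n_y$ of $y$ in $b_{I_1}\cdots b_{I_r}$ counts the factorisations $y=y_1\cdots y_r$ with $y_a\in W_{I_a}$. The matrix $H$ is unitriangular for the Bruhat order, so
$$m_p(I_1,\dots,I_r;w)=\sum_y (H^{-1})_{w,y}\,n_y,\qquad H^{-1}=\sum_{j=0}^{\binom N2}(1-H)^j .$$
This is an expression of the required kind.

**(2)** For an instance of size $s$, all the ranks that occur satisfy $N\le(s\log p)^{C}$, for an absolute constant $C$. By Bertrand's postulate we can find a prime $p$, polynomially bounded in $s$, with $p\ge2N$ for all of them.

Put $\rho=(N-1,\dots,1,0)$ and $\lambda_y=(p-1)\rho+y\rho$. Soergel's theorem ([So]; see [W1, §7]) gives
$$[\Delta(\lambda_y):L(\lambda_w)]={}^ph_{y,w}(1).$$
The partitions $\lambda_y$ have polynomial size $p\binom N2$, so the argument for (1) applies.

**(3)** Keep this choice of $p$. The weights $\lambda_y$ form a convex subset of their linkage class for the strong linkage order. Indeed, the alcove of each $\rho$-shifted weight has a unique vertex in the affine Weyl group orbit of $p\rho$. This vertex is monotone in the linkage order, and the $\lambda_y$ are the weights for which it equals $p\rho$.

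By the strong linkage principle, $H^{-1}$ is therefore a submatrix of the inverse decomposition matrix. Weyl's character formula gives
$$(H^{-1})_{w,y}=\sum_{g\in S_N}\operatorname{sgn}(g)\,\dim L(\lambda_w)_{\lambda_y+\rho-g\rho}.$$
This expresses $H^{-1}$, and hence $m_p$, in the weight multiplicities.

**(4), (5)** Let $\lambda,\mu$ be partitions of $r$, with transposes $\lambda',\mu'$. The number $[\Delta(\lambda):L(\mu)]$ does not depend on the rank, provided both weights are defined. So we may work in $GL_r$. Theorems of Donkin [Do] and Erdmann [Er] give
$$[\Delta(\lambda):L(\mu)]=(T(\mu'):\nabla(\lambda'))=[S^{t(\lambda')}:D^{t(\mu')}],$$
where $t(\nu)=p\nu+(p-1)(r-1,\dots,1,0)$. All these partitions have size polynomial in $p$ and $r$. So (4) and (5) follow from (2). ∎
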